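\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title[Schur forms and the range of Griffiths' conjecture]{Pointwise integral formul\ae{} for Schur forms and the range of Griffiths' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem*{mainapp*}{Main Application}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

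\begin{document}

\begin{abstract}
Let $(E,h)$ be a Griffiths positive vector bundle of rank $r$ on a complex manifold of dimension $n$. We prove that the Schur form $S_\sigma(E,h)$ is weakly positive for every partition $\sigma$ with parts at most two. In particular, Griffiths' conjecture on the weak positivity of characteristic forms is true in rank two, in every dimension.

We then study the range of validity of the conjecture. We show that it is false as soon as $r,n\ge 6$, where counterexamples were known from rank nine on, and that it is true in every rank for decomposably positive bundles. Its stronger version, which asks for Hermitian positive forms, is shown to hold exactly when $r=1$ or $n\le 3$.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex manifold of dimension $n$, and let $(E,h)$ be a Hermitian holomorphic vector bundle of rank $r$ on $X$, with Chern forms $c_j(E,h)$. Write $\Lambda(k,r)$ for the set of partitions $\sigma=(\sigma_1\ge\sigma_2\ge\cdots)$ of $k$ with $\sigma_1\le r$, padded with zeros. Each of them defines a \emph{Schur form}
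$$
S_\sigma(E,h)=\det\bigl(c_{\sigma_j-j+l}(E,h)\bigr)_{1\le j,l\le k}
$$
of bidegree $(k,k)$. A real $(k,k)$-form is \emph{positive}, or weakly positive, if it restricts to a non negative volume form on every complex $k$-plane tangent to $X$. It is \emph{strictly positive} if moreover none of these restrictions vanishes. Griffiths \cite{Gri69} conjectured that the Schur forms of a Griffiths positive bundle are positive. The numerical counterpart of this statement is the theorem of Fulton and Lazarsfeld \cite{FL83}.

Diverio and Fagioli \cite{DF22} proved that the universal Gysin formul\ae{} for flag bundles hold at the level of forms, and deduced the conjecture for a cone of positive combinations of Schur forms. Their formula also expresses each single Schur form as an integral over the flag manifold, but with an integrand whose sign is not controlled. Since then, Wan \cite{Wan26} has proved that $c_3$ is positive, and Du \cite{Du26} has found Griffiths positive bundles with $c_r$ somewhere negative for each $r\ge 9$. To our knowledge, the conjecture had not been decided in any of the ranks $2,\dots,8$.

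We integrate a different function over the flag manifold, namely a product of principal minors of the curvature, and determine its sign when the minors have order at most two. This gives the following (Theorem \ref{thm:main}).

\begin{mainthm*}
Let $(E,h)$ be Griffiths semipositive (resp.\ positive), of any rank, and let $\sigma\in\Lambda(k,r)$ satisfy $\sigma_1\le2$ and $k\le n$. Then $S_\sigma(E,h)$ is positive (resp.\ strictly positive). In particular, Griffiths' conjecture holds in rank two, in every dimension.
\end{mainthm*}

In the second part of the paper we ask how far this can be extended. Two variants of the problem are relevant. In Griffiths' original formulation (see \cite[\S1.1]{Du26}) the forms are required to be \emph{Hermitian positive}, that is, pointwise sums of forms $i^{k^2}\xi\wedge\bar\xi$ with $\xi$ of type $(k,0)$. One may instead strengthen the hypothesis to Finski's \emph{decomposable} positivity \cite{Fin22}, which includes both Nakano and dual Nakano positivity.

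\begin{mainapp*}
For bundles of rank $r$ on manifolds of dimension $n$:
\begin{enumerate}
\item[(i)] Griffiths' conjecture is true if $r\le2$, if $n\le3$, or if $(r,n)=(3,4)$.
\item[(ii)] It is true for all $r,n$ if the bundle is decomposably positive.
\item[(iii)] It is false, already on $\PP^n$, whenever $r\ge6$ and $n\ge 6$.
\item[(iv)] Its Hermitian version is true if and only if $r=1$ or $n\le3$.
\end{enumerate}
\end{mainapp*}

These are Corollary \ref{cor:low} and Theorems \ref{thm:dec}, \ref{thm:six} and \ref{thm:herm}. For $r\ge3$, the affirmative parts of (i) and (iv) use Wan's theorem. We do not determine the exact range for weak positivity: ranks $3$, $4$ and $5$ remain open in general (Remark \ref{rem:open}).

\begin{rem}
Several of our tools come from earlier work. The translation into positive maps is due to Finski \cite{Fin22}, and we write it with the apolar pairing as Du does \cite{Du26}. The normalization in Lemma \ref{lem:scaling} is Gurvits' operator scaling \cite{Gur04}, which Wan applied to $c_3$. The final step of the Main Theorem is a form of Darroch's theorem on Bernoulli sums \cite{Dar64}. That theorem and Hoeffding's \cite{Hoe56} are also named in \cite{Du26}, as a source of inspiration for the counterexample. The idea of building a counterexample from Breuer--Hall maps \cite{Bre06,Hal06} is Du's. The example of \cite{Du26} contains one such map of size six, while ours overlaps two of size four.
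\end{rem}

\section{Curvature matrices and positive maps}
Write $M_r$ for the complex $r\times r$ matrices. On $\C^n$ put
$$
\omega(Y)=i\sum_{p,q}Y_{pq}\,dz_p\wedge d\bar z_q\quad(Y\in M_n),\qquad dV=\prod_p i\,dz_p\wedge d\bar z_p,
$$
so that $\omega(Y)^n=n!\det Y\,dV$. A \emph{curvature matrix} of size $r$ on $\C^n$ is a matrix $\Omega=(\Omega_{\alpha\beta})$ of constant $(1,1)$-forms with $\overline{\Omega_{\alpha\beta}}=\Omega_{\beta\alpha}$. The basic example is the matrix of $\frac{i}{2\pi}\Theta(E,h)$ at a point, in a unitary frame, where $\Theta$ is the Chern curvature. The entries of $\Omega$ commute, so any polynomial on $M_r$ can be evaluated at $\Omega$.

Giving $\Omega$ is the same as giving the linear map $\Phi\colon M_r\to M_n$ defined by
$$
\sum_{\alpha,\beta}t_{\alpha\beta}\,\Omega_{\alpha\beta}=\omega\bigl(\Phi(T)\bigr),\qquad T=(t_{\alpha\beta}).
$$
The matrix $\Omega$ is \emph{Griffiths semipositive} (resp.\ \emph{positive}) when $\Phi(xx^*)$ is positive semidefinite (resp.\ definite) for all $x\ne0$. Both properties are preserved by restriction to subspaces of $\C^n$, by passing to principal submatrices, and by forming block diagonal matrices. They are also preserved by $\Omega\mapsto g^{\tp}\Omega\bar g$ with $g\in GL_r(\C)$, which replaces $\Phi(T)$ by $\Phi(gTg^*)$.

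For polynomials $P,Q$ in the same variables, the \emph{apolar pairing} is
$$
\langle P,Q\rangle=\bigl(P(\partial)Q\bigr)(0).
$$
It is bilinear and symmetric, distinct monomials are orthogonal, and $\langle t^\mu,t^\mu\rangle=\mu!$. Moreover $\langle P,QR\rangle=\langle Q(\partial)P,R\rangle$.

\begin{lem}\label{lem:apolar}
If $P$ is a homogeneous polynomial of degree $n$ on $M_r$, then $P(\Omega)=\langle P,\det\circ\,\Phi\rangle\,dV$.
\end{lem}

\begin{proof}
Apply $P(\partial_T)$ to $\frac1{n!}\bigl(\sum t_{\alpha\beta}\Omega_{\alpha\beta}\bigr)^n=\det\Phi(T)\,dV$.
\end{proof}

Every Griffiths positive curvature matrix occurs on a compact manifold. By \cite[\S3]{Du26} one can even take $N=1$ in the next lemma, but this weaker version is enough for us.

\begin{lem}\label{lem:realize}
Let $\Omega$ be Griffiths positive of size $r$ on $\C^n$. For $N$ large, $\OO_{\PP^n}(N)^{\oplus r}$ has a Griffiths positive metric with curvature matrix $\Omega$ at $0\in\C^n\subset\PP^n$.
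\end{lem}

\begin{proof}
Write $\Omega_{\alpha\beta}=\omega(A_{\alpha\beta})$ and set
$$
H_{\alpha\beta}(z)=\delta_{\alpha\beta}-2\pi\chi(z)\sum_{p,q}(A_{\alpha\beta})_{pq}z_p\bar z_q,
$$
where $\chi$ is a cut-off function with small support, equal to $1$ near $0$. Then $H$ is a metric on the trivial bundle over $\PP^n$, and $\frac i{2\pi}\bar\partial(H^{-1}\partial H)=\Omega$ at $0$. Hence $H$ is Griffiths positive on a ball $\{|z|\le\delta\}$.

Choose a smooth convex non decreasing function $\kappa$, constant near $0$, with $\kappa(s)=s$ for $s\ge\log(1+\delta^2)$. The weight $\psi=\kappa(\log(1+|z|^2))$ defines a semipositive metric on $\OO(1)$, flat near $0$ and equal to the Fubini--Study metric outside the ball. By compactness, $He^{-N\psi}$ is Griffiths positive for $N$ large.
\end{proof}

\section{Pointwise integral formul\ae{}}
Let $D_j(T)$ be the leading principal minor of order $j$ of $T\in M_r$, with $D_0=1$. For $\sigma\in\Lambda(k,r)$, let $\lambda$ be the conjugate partition, and put
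$$
D_\sigma=\prod_jD_{\sigma_j}=\prod_{j=1}^rD_j^{\lambda_j-\lambda_{j+1}}.
$$
We regard $S_\sigma$ as a polynomial on $M_r$, by means of $\det(I+sT)=\sum c_j(T)s^j$. By the dual Jacobi--Trudi identity, it is the character of the irreducible polynomial representation $\rho$ of $GL_r(\C)$ with highest weight $\lambda$. The next proposition is classical representation theory, applied to the curvature. All invariant measures below have total mass one.

\begin{prop}\label{prop:flag}
For every curvature matrix $\Omega$ of size $r$,
\begin{equation}\label{eq:flag}
S_\sigma(\Omega)=\dim\rho\int_{U(r)}D_\sigma(u^*\Omega u)\,du.
\end{equation}
Conversely, if $g_\varepsilon=\diag(\varepsilon,\varepsilon^2,\dots,\varepsilon^{r})$, then
\begin{equation}\label{eq:limit}
D_\sigma(\Omega)=\lim_{\varepsilon\to0^+}\varepsilon^{-2\sum j\lambda_j}\,S_\sigma(g_\varepsilon\Omega g_\varepsilon).
\end{equation}
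\end{prop}

\begin{proof}
It suffices to prove both formul\ae{} for polynomials in $T\in M_r$. Fix a $U(r)$-invariant Hermitian product, so that $\rho(T^*)=\rho(T)^*$, and a unit highest weight vector $v$. A general $T$ can be written as $L\,\diag(D_j/D_{j-1})\,U$, with $L^*$ and $U$ upper unitriangular. Since $\rho(L^*)$ and $\rho(U)$ fix $v$, we get $v^*\rho(T)v=D_\sigma(T)$.

By Schur's lemma, the average of $\rho(u)vv^*\rho(u)^*$ is $I/\dim\rho$, which gives \eqref{eq:flag}. For \eqref{eq:limit}, compute $S_\sigma(g_\varepsilon Tg_\varepsilon)=\tr\bigl(\rho(g_\varepsilon^2)\rho(T)\bigr)$ in an orthonormal basis of weight vectors. The weight $\lambda$ has multiplicity one, and every other weight $\mu$ satisfies $\sum j\mu_j>\sum j\lambda_j$.
\end{proof}

The integrand in \eqref{eq:flag} depends only on the flag defined by $u$, so this is an integral along the fibers of the complete flag bundle. By \eqref{eq:limit}, nothing is lost in studying the integrand alone.

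\begin{cor}\label{cor:transfer}
Let $\Omega$ be Griffiths semipositive of size $r$ on $\C^{n_0}$, and suppose that $D_\sigma(\Omega)$ is not positive. Then for every $n\ge n_0$ there is a Griffiths positive metric on some $\OO_{\PP^n}(N)^{\oplus r}$ whose Schur form $S_\sigma$ is not positive. The same holds with Hermitian positivity of forms in place of positivity.
\end{cor}

\begin{proof}
Both cones of forms are closed and stable under restriction to subspaces. Pull $\Omega$ back by a projection $\C^n\to\C^{n_0}$. By \eqref{eq:limit}, $S_\sigma(g_\varepsilon\Omega g_\varepsilon)$ lies outside the cone for some $\varepsilon>0$. This persists for the Griffiths positive matrix $g_\varepsilon\Omega g_\varepsilon+\eta\,\omega(I_n)I_r$ if $\eta>0$ is small. Apply Lemma \ref{lem:realize}.
\end{proof}

We now compute $(\det\Omega)^m$ for $\Omega$ of size two on $\C^{2m}$, $m\ge1$. Call such an $\Omega$ \emph{balanced} if $\Phi(I_2)=I_{2m}$ and $\tr\Phi(T)=m\tr T$ for all $T$.

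\begin{lem}\label{lem:scaling}
If $\Omega$ is Griffiths positive, there is $g\in SL_2(\C)$ such that $g^{\tp}\Omega\bar g$ is balanced in suitable linear coordinates on $\C^{2m}$.
\end{lem}

\begin{proof}
Let $f=\det\circ\,\Phi$. By compactness and homogeneity, $f(T)\ge c\,(\tr T)^{2m}$ for $T\ge0$, with $c>0$. So $f$ attains its minimum on $\{T>0,\ \det T=1\}$, say at $gg^*$ with $g\in SL_2(\C)$. Replacing $\Phi(T)$ by $\Phi(gTg^*)$ moves the minimum to $I_2$. A linear change of coordinates, which multiplies $f$ by a positive constant, gives $\Phi(I_2)=I_{2m}$. For $H$ traceless and Hermitian we then have $0=\frac{d}{ds}\big|_{s=0}f(e^{sH})=\tr\Phi(H)$, and the lemma follows.
\end{proof}

Identify $\PP^1$ with the set of rank one orthogonal projections $P\in M_2$, and define functions $b_\ell$ on it by
$$
\det\bigl(t\,\Phi(P)+\Phi(I-P)\bigr)=\sum_{\ell=0}^{2m}b_\ell(P)\,t^\ell.
$$

\begin{prop}\label{prop:ranktwo}
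For every curvature matrix of size two on $\C^{2m}$,
$$
(\det\Omega)^m=m!\,(m+1)!\left(\int_{\PP^1}\Bigl(b_m-\frac{b_{m-1}+b_{m+1}}2\Bigr)dP\right)dV.
$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:apolar} we have to compute $\det(\partial_T)^mf$, where $f=\det\circ\,\Phi$. In the linear coordinates
$$
T=\begin{pmatrix}x_0+ix_3&x_1+ix_2\\-x_1+ix_2&x_0-ix_3\end{pmatrix},
$$
the operator $4\det(\partial_T)$ is the Laplacian $\Delta$ of $\R^4$, and the unit sphere is $SU(2)$. Write $f=\sum_{j=0}^m|x|^{2m-2j}f_{2j}$, with $f_{2j}$ harmonic and homogeneous of degree $2j$. The terms with $j>0$ are killed both by $\Delta^m$ and by averaging over the sphere. Since $\Delta^m|x|^{2m}=4^mm!(m+1)!$, we obtain
$$
\det(\partial_T)^mf=m!\,(m+1)!\int_{SU(2)}f(U)\,dU.
$$
In polar coordinates $U=e^{i\theta}P+e^{-i\theta}(I-P)$ with $\theta\in[0,\pi]$, and $dU=\frac1\pi(1-\cos2\theta)\,d\theta\,dP$. As $f(U)=\sum_\ell b_\ell(P)e^{2i(\ell-m)\theta}$, integration in $\theta$ gives the formula.
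\end{proof}

\subsection{Main result}
For a balanced Griffiths positive $\Omega$, the sequence $b_\ell(P)$ is the law of a sum of independent Bernoulli variables with total mean $m$. Darroch \cite{Dar64} proved that such a law is largest at $m$. We include a proof of the quantitative form that we use, without claiming it as new.

\begin{lem}\label{lem:darroch}
Let $p_1,\dots,p_{2m}\in(0,1)$ have sum $m$, let $q_j=1-p_j$, and write $\prod_j(q_j+p_jt)=\sum b_\ell t^\ell$. Then $b_{m\pm1}\le\frac m{m+1}\,b_m$.
\end{lem}

\begin{proof}
Exchanging the $p_j$ and the $q_j$ reverses the sequence, so it is enough to treat $b_{m+1}$. Let $b^j_\ell$ be the coefficients of the product without its $j$-th factor, and let $d_j=b^j_{m-1}-b^j_m$. Differentiating the product gives $\ell b_\ell=\sum_jp_jb^j_{\ell-1}$. Also $b_m=b^j_{m-1}-q_jd_j$ for every $j$. Using $\sum p_j=m$, we deduce
\begin{equation}\label{eq:two}
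mb_m-(m+1)b_{m+1}=\sum_jp_jd_j,\qquad\sum_jp_jq_jd_j=0.
\end{equation}

We claim that $d_j<0<d_l$ implies $p_j<p_l$. Let $e_\ell\ge0$ be the coefficients of the product without its $j$-th and $l$-th factors, and put
$$
L(p)=p\,(e_{m-2}-e_{m-1})+(1-p)(e_{m-1}-e_m).
$$
Then $d_j=L(p_l)$ and $d_l=L(p_j)$. If $p_l\le p_j$, the affine function $L$ is increasing and $L(0)<0<L(1)$. Thus $e_{m-1}$ is smaller than both $e_m$ and $e_{m-2}$. This contradicts Newton's inequality $e_{m-1}^2\ge e_{m-2}e_m$, and proves the claim.

Consequently there is $\kappa\in\R$ with $(q_j^{-1}-\kappa)d_j\ge0$ for all $j$. By \eqref{eq:two},
\[
mb_m-(m+1)b_{m+1}=\sum_jp_jq_j\,(q_j^{-1}-\kappa)\,d_j\ge0.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:main}
Let $(E,h)$ be Griffiths semipositive (resp.\ positive) of rank $r$, and let $\sigma\in\Lambda(k,r)$ with $\sigma_1\le2$ and $k\le n$. Then $S_\sigma(E,h)$ is positive (resp.\ strictly positive).
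\end{thm}

\begin{proof}
The statement concerns the curvature matrix $\Omega$ at one point. Adding $\eta\,\omega(I_n)I_r$ and letting $\eta\to0^+$, we may suppose that $\Omega$ is Griffiths positive.

First let $\Omega$ have size two on $\C^{2m}$. The substitution of Lemma \ref{lem:scaling} does not change $\det\Omega$, so we may take $\Omega$ balanced. For $P\in\PP^1$, the matrices $\Phi(P)$ and $I-\Phi(P)=\Phi(I-P)$ are positive definite, and $\tr\Phi(P)=m$. Lemma \ref{lem:darroch} therefore applies to the eigenvalues of $\Phi(P)$, and Proposition \ref{prop:ranktwo} gives
\begin{equation}\label{eq:lower}
(\det\Omega)^m\ge(m!)^2\left(\int_{\PP^1}b_m\,dP\right)dV>0.
\end{equation}

In general, restrict $\Omega$ to a $k$-plane. We have $D_\sigma=D_1^aD_2^m$ with $a+2m=k$. Choose coordinates in which $D_1(\Omega)=\omega(I_k)$. The coefficient of $dV$ in $D_\sigma(\Omega)$ is then $a!$ times the sum of the coefficients of the restrictions of $D_2(\Omega)^m$ to the coordinate $2m$-planes. These are strictly positive, by \eqref{eq:lower} if $m\ge1$ and trivially if $m=0$. Hence $D_\sigma(\Omega)>0$. The same applies to each $u^*\Omega u$, and \eqref{eq:flag} concludes the proof.
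\end{proof}

\begin{rem}
The proof gives a sharp bound. In the situation of Lemma \ref{lem:darroch} one has $b_m\ge4^{-m}\binom{2m}m$, by Hoeffding \cite[Theorem 5]{Hoe56}. For $\Omega$ balanced and Griffiths positive we have $c_1^{2m}=(2m)!\,dV$, so \eqref{eq:lower} yields $(4c_2)^m\ge c_1^{2m}$. Equality holds for $\Omega=\frac12\omega(I_{2m})I_2$. For $m=1$ this is the Kobayashi--L\"ubke inequality.
\end{rem}

\section{Application to Griffiths' conjecture}
A $(k,k)$-form is \emph{strongly positive} if it is pointwise a sum of forms $i^{k^2}\xi\wedge\bar\xi$ with $\xi$ a decomposable $(k,0)$-form. Strong positivity implies Hermitian positivity, which implies positivity, and the three notions agree for $k=0,1,n-1,n$ \cite[Chapter III, \S1.A]{Dem12}.

\begin{quest}[\cite{Gri69}]\label{quest}
Are all Schur forms of a Griffiths positive bundle of rank $r$ on an $n$-dimensional manifold positive?
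\end{quest}

The answer was known to be affirmative for the signed Segre forms, where $\sigma=(1,\dots,1)$ \cite{Gul12}, for $c_2$ \cite{Gri69,Fag22a}, for $c_1c_2-c_3$ in rank three \cite{Fag22a}, and for $c_3$ \cite{Wan26}. Positive combinations of Schur forms were obtained as push-forwards in \cite{DF22,Fag22b}. In rank two, $c_2^2$ is covered by the theorem of B\l ocki and Pli\'s that the square of a positive $(2,2)$-form is positive \cite{BP13}. Products of positive forms need not be positive, so this does not reach the higher powers.

Theorem \ref{thm:main} answers Question \ref{quest} for $r\le2$. Wan's theorem \cite{Wan26} states that $\det\Omega>0$ for every Griffiths positive $\Omega$ of size three on $\C^3$. Together they give the following.

\begin{cor}\label{cor:low}
For a Griffiths positive bundle, the forms $S_{(3,1,\dots,1)}$ of degree $k\le n$ are strictly positive. Hence so are all Schur forms of degree $k\le\min(4,n)$, except possibly $c_4$. In particular, Question \ref{quest} has an affirmative answer if $n\le3$ or $(r,n)=(3,4)$.
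\end{cor}

\begin{proof}
For $\sigma=(3,1,\dots,1)$ we have $D_\sigma=D_1^{k-3}D_3$. Repeat the last paragraph of the proof of Theorem \ref{thm:main}, with Wan's theorem in place of \eqref{eq:lower}. The only partitions of $k\le4$ with $\sigma_1>2$ are $(3)$, $(3,1)$ and $(4)$.
\end{proof}

\subsection{Decomposably positive bundles}
Following \cite{Fin22}, call $(E,h)$ \emph{decomposably semipositive} if, at each point, $\langle\Theta(E,h)v,v\rangle_h(\tau,\bar\tau)$ is a sum of squared moduli of bilinear and of sesquilinear forms in $(\tau,v)$. Equivalently, there are $n\times r$ matrices $K_j,L_j$ with
\begin{equation}\label{eq:dec}
\Phi(T)=\sum_jK_jTK_j^*+\sum_jL_jT^{\tp}L_j^*.
\end{equation}
It is \emph{decomposably positive} if it is also Griffiths positive. The cases where only one of the two sums occurs are Nakano and dual Nakano semipositivity, for which the Schur forms are known to be positive \cite{Li21,Fin22}. Wan \cite{Wan23} raised the general case, and settled it when the two sums are supported on complementary subspaces of $T_{X,x}$ or on orthogonal subspaces of $E_x$.

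\begin{thm}\label{thm:dec}
If $(E,h)$ is decomposably semipositive (resp.\ positive), all its Schur forms of degree $k\le n$ are positive (resp.\ strictly positive).
\end{thm}

\begin{proof}
By \eqref{eq:flag} it suffices to treat $D_\sigma(\Omega)$ on a $k$-plane. This form is the determinant of the block diagonal matrix whose blocks are the leading principal submatrices of $\Omega$ of orders $\sigma_1,\sigma_2,\dots$. That matrix has size $k$, is again of the form \eqref{eq:dec}, and is Griffiths positive if $\Omega$ is. We are thus reduced to $\det\Omega$ with $r=n$.

Let $Z=\sum g_jK_j$ and $W=\sum g'_jL_j$, where the $g_j,g'_j$ are independent standard complex Gaussian variables. Consider the random $1$-forms
$$
\varphi_\alpha=\sum_p\bigl(Z_{p\alpha}\,dz_p-\overline{W}_{p\alpha}\,d\bar z_p\bigr),\qquad
\psi_\alpha=\sum_p\bigl(W_{p\alpha}\,dz_p+\overline{Z}_{p\alpha}\,d\bar z_p\bigr).
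$$
By \eqref{eq:dec},
$$
\EE(i\,\varphi_\alpha\wedge\psi_\beta)=i\sum_{p,q}\EE\bigl(Z_{p\alpha}\overline Z_{q\beta}+W_{p\beta}\overline W_{q\alpha}\bigr)dz_p\wedge d\bar z_q=\Omega_{\alpha\beta}.
$$
A product of two coefficients of the $\varphi$'s has expectation zero, and likewise for the $\psi$'s. So Wick's formula for $\EE\prod_\alpha i\,\varphi_\alpha\wedge\psi_\alpha$ involves only the pairings of $\varphi_\alpha$ with $\psi_{\tau(\alpha)}$, for $\tau$ a permutation. Reordering the $\psi$'s produces the sign of $\tau$. Therefore
\begin{equation}\label{eq:wick}
\det\Omega=\EE\prod_\alpha i\,\varphi_\alpha\wedge\psi_\alpha=\EE(\det M)\,dV,\qquad M=\begin{pmatrix}Z&W\\-\overline W&\overline Z\end{pmatrix}.
\end{equation}
(For $W=0$ this is the Gaussian formula for the quantum permanent \cite{Gur04}.)

The matrix $M$ commutes with the antilinear map $J(v_1,v_2)=(\bar v_2,-\bar v_1)$, and $J^2=-1$. Hence its non real eigenvalues come in conjugate pairs, and its real eigenvalues have even algebraic multiplicity. Thus $\det M\ge0$, which settles the semipositive case.

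Suppose that $\det\Omega=0$. By \eqref{eq:wick}, the real vector space $\mathcal M$ of all values of $M$ consists of singular matrices. Take $M_0\in\mathcal M$ of maximal rank $\ell$. The minors of order $\ell+1$ of $M_0+sM$ vanish for all $s\in\R$ and $M\in\mathcal M$. Their first order terms in $s$ show that $M(\ker M_0)\subset\operatorname{im}M_0$.

The kernels of $M_0$ and $M_0^{\tp}$ are non zero and $J$-stable. They therefore contain vectors $v=(v_1,v_2)$ and $u=(u_1,u_2)$, respectively, with $v_1,u_1\ne0$. We have $u^{\tp}Mv=u^{\tp}MJv=0$ for all values of the $g_j,g_j'$. The coefficient of $g_j$ in the first identity and that of $g'_j$ in the second give $u_1^{\tp}K_jv_1=u_1^{\tp}L_j\bar v_1=0$. So $u_1^{\tp}\Phi(v_1v_1^*)\bar u_1=0$, and $\Omega$ is not Griffiths positive.
\end{proof}

\subsection{A counterexample in rank six}
For $Y\in M_2$ let $Y^\sharp=(\tr Y)I-Y$ be the adjugate. The map $\sharp$ is a linear involution which reverses products and preserves $\tr$ and $\det$. It is self-adjoint for the bilinear form $(G,H)=\sum G_{jl}H_{jl}$, its trace as an operator on $M_2$ is $-2$, and
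\begin{equation}\label{eq:polar}
\det(G+H)=\det G+\det H+\tr(GH^\sharp).
\end{equation}
Write $T\in M_6$ in $2\times2$ blocks as
$$
T=\begin{pmatrix}A&W&*\\W'&B&V'\\ *&V&C\end{pmatrix},\qquad a=\tr A,\quad b=\tr B,\quad c=\tr C,
$$
and define
\begin{equation}\label{eq:map}
\Phi_6(T)=\begin{pmatrix}
A+bI&2W+W'^\sharp&0\\
2W'+W^\sharp&(a+b+c)I&V'+2V^\sharp\\
0&V+2V'^\sharp&C^\sharp+bI
\end{pmatrix}.
\end{equation}

\begin{lem}\label{lem:positive}
The curvature matrix associated with $\Phi_6$ is Griffiths semipositive.
\end{lem}

\begin{proof}
For $x=(x_1,x_2,x_3)$ and $y=(y_1,y_2,y_3)$ in $(\C^2)^3$, put $\alpha_j=y_j^*x_j$ and $\beta_j=\det(x_j,y_j)$. We have $y_j^*(x_jx_l^*)y_l=\alpha_j\bar\alpha_l$ and, by the Cauchy--Binet formula,
$$
y_j^*(x_lx_j^*)^\sharp y_l=\bar\beta_j\beta_l,\qquad|\alpha_j|^2+|\beta_j|^2=|x_j|^2|y_j|^2.
$$
It follows that
\begin{multline*}
y^*\Phi_6(xx^*)y=|\alpha_1+\alpha_2|^2+|\beta_2+\beta_3|^2\\
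+\sum_{j=1,3}\Bigl(|x_j|^2|y_2|^2+|x_2|^2|y_j|^2+2\operatorname{Re}(\alpha_j\bar\alpha_2+\bar\beta_j\beta_2)\Bigr).
\end{multline*}
The last two summands are Breuer--Hall forms. They are non negative because $|\alpha_j\bar\alpha_2+\bar\beta_j\beta_2|\le|x_j||y_j||x_2||y_2|$, by the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{prop:value}
We have $\langle\det,\det\circ\,\Phi_6\rangle=-64$.
\end{prop}

\begin{proof}
The polynomial $\det\Phi_6(T)$ does not involve the starred blocks, and involves $B$ only through $b$. So in $\det(\partial_T)$ we may replace the starred blocks by $0$, and $\partial_B$ by $I\partial_b$.

Put $M=W'A^\sharp W$ and $N=V'C^\sharp V$. When the starred blocks vanish and the central block is $bI$, the Schur complement formula and \eqref{eq:polar} show that the determinant is
\begin{multline*}
\delta=b^2\det A\det C-b\det C\tr M-b\det A\tr N\\
+\det C\det(WW')+\det A\det(VV')+\tr(MN^\sharp).
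\end{multline*}
We must compute $\langle\delta,\tilde\delta\rangle$, in the variables $b$ and the entries of $A$, $C$, $W$, $W'$, $V$, $V'$. Here a tilde means substitution of the blocks of \eqref{eq:map}: thus $\tilde A=A+bI$, $\tilde b=a+b+c$, $\tilde W=2W+W'^\sharp$, and so on. The six terms of $\delta$ have distinct bidegrees in the groups of variables $(W,W')$ and $(V,V')$, and the substitution preserves these bidegrees. Hence each term pairs only with its own transform.

For matrices of polynomials write $\pair GH=\sum\langle G_{jl},H_{jl}\rangle$. We shall use
\begin{gather*}
\langle\det A,\det A\rangle=\langle\det A,a^2\rangle=2,\\
\pair{A^\sharp}{A^\sharp}=4,\qquad\pair{A^\sharp}{A}=-2,\qquad\pair{A^\sharp}{aI}=2,
\end{gather*}
and the same values for $C$. Moreover, for matrices $G,H,G',H'$ independent of $W,W'$, pairing in the variables $W,W'$ gives
\begin{multline}\label{eq:contract}
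\bigl\langle\tr(W'GWH),\ \tr\bigl((\mu W'+\nu W^\sharp)G'(\mu W+\nu W'^\sharp)H'\bigr)\bigr\rangle\\
=\mu^2(G,G')(H,H')+\nu^2(G,G'^\sharp)(H,H'^\sharp).
\end{multline}
Indeed, the part of the second trace which is bilinear in $W$ and $W'$ is $\mu^2\tr(W'G'WH')+\nu^2\tr(W'G'^\sharp WH'^\sharp)$. We apply \eqref{eq:contract} with $(\mu,\nu)=(2,1)$ to $W,W'$, and with $(\mu,\nu)=(1,2)$ to $V,V'$.

\smallskip
\emph{First term.} Its transform is $(a+b+c)^2(\det A+ab+b^2)(\det C+bc+b^2)$. In this expression we may replace $\det A$ by $a^2$ and $\det C$ by $c^2$. The pairing is then $8$ times the coefficient of $a^2b^2c^2$. Each monomial of $(a+b+c)^2$ is completed to $a^2b^2c^2$ in exactly one way, so this coefficient is $9$. The contribution is $72$.

\smallskip
\emph{Second and third terms.} Pairing $\det C$ with $\tilde b\det\tilde C$ in the variables $C$ gives $2(a+2b)$. The part of $(a+2b)\tilde A^\sharp$ which is bilinear in $A$ and $b$ is $b(aI+2A^\sharp)$. By \eqref{eq:contract} with $H=H'=I$, the second term contributes
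$$
2\cdot2\,\bigl(4\pair{A^\sharp}{aI+2A^\sharp}+\pair{A^\sharp}{aI+2A}\bigr)=4(40-2)=152.
$$
Since $\tilde C^\sharp=C+bI$, the third term similarly contributes
$$
2\cdot2\,\bigl(\pair{C^\sharp}{cI+2C}+4\pair{C^\sharp}{cI+2C^\sharp}\bigr)=152.
$$

\smallskip
\emph{Fourth and fifth terms.} By \eqref{eq:polar}, the part of $\det\tilde W\det\tilde W'$ of degree two in each of $W$ and $W'$ is $17\det W\det W'+4(\tr WW')^2$. Both $\det W\det W'$ and $(\tr WW')^2$ pair with $\det W\det W'$ to give $4$. The fourth term thus contributes $2\cdot4\cdot21=168$. The same computation with $V,V'$ gives $168$ for the fifth.

\smallskip
\emph{Sixth term.} It does not contain $b$, so we may set $b=0$ in its transform. For constant $H,H'$, formula \eqref{eq:contract} gives
\begin{align*}
\langle\tr(MH),\tr(\tilde MH')\rangle&=16\,(H,H')-2\,(H,H'^\sharp),\\
\langle\tr(NH),\tr(\tilde NH')\rangle&=-2\,(H,H')+16\,(H,H'^\sharp).
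\end{align*}
Sum the second identity over the four matrix units $H$, first with $H'=H$ and then with $H'=H^\sharp$. We get
$$
\pair N{\tilde N}=-8-32=-40,\qquad\pair N{\tilde N^\sharp}=4+64=68.
$$
The variables of $M,\tilde M$ are disjoint from those of $N,\tilde N$, so the first identity yields
$$
\langle\tr(MN^\sharp),\tr(\tilde M\tilde N^\sharp)\rangle=16\cdot(-40)-2\cdot68=-776.
$$

The total is $72+2\cdot152+2\cdot168-776=-64$.
\end{proof}

\begin{thm}\label{thm:six}
Let $\sigma\in\Lambda(k,r)$ satisfy $\sigma_m-\sigma_{m+1}\ge6$ for some $m$, and let $n\ge k$. Then some $\OO_{\PP^n}(N)^{\oplus r}$ carries a Griffiths positive metric whose Schur form $S_\sigma$ is not positive. This applies in particular to $c_k$ for $6\le k\le\min(r,n)$.
\end{thm}

\begin{proof}
Let $\Omega'$ be the curvature matrix of size six on $\C^{6m}$ associated with $T\mapsto\Phi_6(T)\oplus T^{\oplus(m-1)}$. It is Griffiths semipositive by Lemma \ref{lem:positive}. Cayley's identity \cite[Theorem 2.1]{CSS13} states that, on $M_6$,
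$$
\det(\partial)\,{\det}^j=j(j+1)\cdots(j+5)\,{\det}^{j-1}.
$$
Hence $\langle\det^m,\det^{m-1}\cdot(\det\circ\,\Phi_6)\rangle$ is a positive multiple of $\langle\det,\det\circ\,\Phi_6\rangle$. By Lemma \ref{lem:apolar} and Proposition \ref{prop:value}, $(\det\Omega')^m<0$.

Let $\lambda$ be the conjugate of $\sigma$, and $s=\sigma_{m+1}$. For each $j\in\{1,\dots,r\}$ outside $\{s+1,\dots,s+6\}$, add a factor $\C^{\lambda_j}$ to the base, with standard K\"ahler form $\omega_j$. The total dimension is $k$, and
$$
\Omega=\diag(\omega_1,\dots,\omega_s,\Omega',\omega_{s+7},\dots,\omega_r)
$$
is Griffiths semipositive. Exactly $m$ parts of $\sigma$ are at least $s+6$, and the others are at most $s$. Thus $D_\sigma(\Omega)=(\det\Omega')^m\wedge\prod_j\omega_j^{\lambda_j}<0$, and Corollary \ref{cor:transfer} applies.
\end{proof}

\subsection{Hermitian and strong positivity}
The forms obtained in \cite{DF22} are strongly positive. We show that this cannot be asked of any Schur form other than the signed Segre forms. In particular, the notion of positivity in the Main Theorem cannot be strengthened in this way.

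\begin{thm}\label{thm:herm}
Let $\sigma\in\Lambda(k,r)$ and $n\ge k+2$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\sigma=(1,\dots,1)$;
\item[(b)] $S_\sigma(E,h)$ is strongly positive for every Griffiths positive bundle of rank $r$ on an $n$-dimensional manifold;
\item[(c)] $S_\sigma(E,h)$ is Hermitian positive for every such bundle on $\PP^n$.
\end{enumerate}
Consequently, the Hermitian version of Griffiths' conjecture holds in rank $r$ and dimension $n$ if and only if $r=1$ or $n\le3$.
\end{thm}

\begin{proof}
The implication (a)$\Rightarrow$(b) is in \cite{Gul12,DF22}, and also follows from \eqref{eq:flag} since $D_\sigma=D_1^k$. The implication (b)$\Rightarrow$(c) is clear.

Suppose that $\sigma_1\ge2$, and put $m=\lambda_2\ge1$ and $a=\lambda_1-\lambda_2$. On $\C^4$, with coordinates $z_1,z_2,w_1,w_2$, consider
$$
\Omega^0_{\alpha\beta}=i\,dz_\alpha\wedge d\bar z_\beta+i\,dw_\beta\wedge d\bar w_\alpha,\qquad\alpha,\beta=1,2,
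$$
which is associated with $T\mapsto T\oplus T^{\tp}$. Let $\Omega^1$ be associated with $T\mapsto t_{11}I_a\oplus T^{\oplus(m-1)}$, on a further factor $\C^{a+2m-2}$. With $\omega_j$ on $\C^{\lambda_j}$ as above, the matrix
$$
\Omega=\diag(\Omega^0+\Omega^1,\omega_3,\dots,\omega_r)
$$
is Griffiths semipositive on $\C^4\times\C^{k-2}$. By Lemma \ref{lem:apolar}, the component of $D_\sigma(\Omega)$ of top degree on $\C^{k-2}$ is a positive multiple of $R(\Omega^0)\wedge dV_{\C^{k-2}}$, where
$$
R=\partial_{11}^a\det(\partial)^{m-1}\bigl(t_{11}^a(\det T)^m\bigr).
$$
This polynomial has degree one in each row and each column of $T$. So $R=\mu\,t_{11}t_{22}-\nu\,t_{12}t_{21}$, with
$$
\nu=\bigl\langle(-t_{12}t_{21})\,t_{11}^a(\det T)^{m-1},\ t_{11}^a(\det T)^m\bigr\rangle.
$$
Expanding both arguments in the orthogonal family $t_{11}^a(t_{11}t_{22})^j(-t_{12}t_{21})^{m-j}$ shows that $\nu>0$.

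Put $\xi_j=dz_j\wedge dw_j$. In $R(\Omega^0)$ the coefficient of $\xi_1\wedge\bar\xi_1$ is zero, while that of $\xi_1\wedge\bar\xi_2$ is $-\nu\ne0$. A Hermitian positive form has a positive semidefinite matrix of coefficients, in which a zero diagonal entry forces a zero row. Hence $D_\sigma(\Omega)$ is not Hermitian positive, and (c) fails by Corollary \ref{cor:transfer}.

For the last assertion, take $\sigma=(2)$ when $r\ge2$ and $n\ge4$. For $r=1$ the Schur forms are powers of $c_1$. For $n\le3$ the notions of positivity coincide, and Corollary \ref{cor:low} applies.
\end{proof}

\subsection{Examples}
Write $\bar s_j=S_{(1^j)}(E,h)$ for the signed Segre forms of a Griffiths semipositive bundle, with $\bar s_0=1$. Inequalities below are in the sense of positive forms.

\subsubsection{Rank two}
The Schur forms are the products $c_2^m\wedge\bar s_j$, and all are positive by Theorem \ref{thm:main}. The first case beyond the results recalled after Question \ref{quest} is $c_2^3\ge0$ on a sixfold. Although all powers of $c_2$ are positive, $c_2$ itself need not be Hermitian positive on a fourfold.

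\subsubsection{Arbitrary rank}
By the Jacobi--Trudi identity, Theorem \ref{thm:main} says that the signed Segre forms are pointwise log-concave:
$$
\bar s_a\wedge\bar s_b\ \ge\ \bar s_{a+1}\wedge\bar s_{b-1},\qquad a\ge b\ge1.
$$
For $(a,b)=(2,1)$, $(2,2)$ and $(3,3)$ this is the positivity of
$$
c_1c_2-c_3,\qquad c_2^2-c_1c_3,\qquad c_2^3-2c_1c_2c_3+c_3^2+c_1^2c_4-c_2c_4.
$$
By Theorem \ref{thm:herm}, for $r\ge2$ none of these polynomials belongs to the cone constructed in \cite{DF22}.

\begin{rem}\label{rem:open}
The pairs $(r,n)$ for which we leave Question \ref{quest} undecided are those with $\min(r,n)\in\{4,5\}$, and those with $r=3$ and $n\ge5$. The first open cases are $c_4$ in rank four on a fourfold, and $c_2c_3$ in rank three on a fivefold. By Theorem \ref{thm:dec}, any counterexample must have curvature which is not of the form \eqref{eq:dec}.
\end{rem}

\end{document}
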